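\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,latexsym}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}

\newcommand{\e}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[Characteristically simple groups]{Characteristically simple acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a 2-generated torsion-free group which is characteristically simple and acylindrically hyperbolic. In particular, a finitely generated characteristically simple group need not be a direct product of simple groups. This answers a question going back to J.\,S.~Wilson. More generally, every countably infinite group acts on some 2-generated acylindrically hyperbolic group without preserving any proper nontrivial normal subgroup or any unbounded quasimorphism.
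\end{abstract}

\maketitle

\section{Introduction}

In 1954, McLain~\cite{McLain} showed that an infinite characteristically simple group, unlike a finite one, can be very far from a direct product of simple groups. Further examples were given by Hall~\cite{Hall} and Wilson~\cite{Wilson}. These examples are not finitely generated, and the following question goes back to Wilson's paper of 1976: {\it is every finitely generated characteristically simple group a direct product of simple groups?} We answer it in the negative, and we find the counterexamples among acylindrically hyperbolic groups.

\begin{definition}
Suppose that a group $Q$ acts on a nontrivial group $H$ by automorphisms. We call $H$ {\it $Q$-simple} if $1$ and $H$ are its only $Q$-invariant normal subgroups. The group $H$ is {\it characteristically simple} if it is ${\rm Aut}(H)$-simple.
\end{definition}

Our main result is Theorem~A in Section~7. The following special case already answers the question.

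\medskip

\noindent
{\bf Theorem A$'$.} (see Theorem A) {\it There exists a 2-generated torsion-free group $H$ which is characteristically simple and acylindrically hyperbolic. It is an amalgamated product of two free groups. It is directly indecomposable and has no simple subnormal subgroups.}

\medskip

Theorem~A says in addition that $H$ can be made $Q$-simple for any prescribed countably infinite group $Q$, and that all $Q$-invariant quasimorphisms of $H$ can be made bounded. With more general factors in the amalgam, $H$ can contain any prescribed countable group.

\begin{remark}
We know of no earlier counterexample to Wilson's question. Acylindrical hyperbolicity is much more than the question asks for: such a group is SQ-universal and has uncountably many normal subgroups~\cite{DGO}.

The known results on automorphisms of groups with hyperbolic features point in the opposite direction. Coulon and Fournier-Facio~\cite{CF} constructed infinite simple characteristic quotients of non-abelian free groups and of many related groups. Fournier-Facio and Wade~\cite{FW} proved that non-elementary hyperbolic groups and finitely generated groups with infinitely many ends have infinite-dimensional spaces of ${\rm Aut}$-invariant homogeneous quasimorphisms. Their proof uses results of Genevois and Horbez~\cite{Gen,GH}. By Theorem~A, neither conclusion holds for all finitely generated acylindrically hyperbolic groups.
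\end{remark}

The next two theorems are deduced from Theorem~A in Section~8. The first shows that one automorphism suffices. The second shows that the assumption on $Q$ is sharp.

\medskip

\noindent
{\bf Theorem B.} {\it There exists a 3-generated torsion-free group $G=H\rtimes\mathbb{Z}$ such that $H$ is 2-generated and acylindrically hyperbolic, and every nontrivial normal subgroup of $G$ contains $H$.}

\medskip

\noindent
{\bf Theorem C.} {\it Let $Q$ be a countable group. If $Q$ is finite, then every finitely generated $Q$-simple group is a direct product of simple groups. If $Q$ is infinite, then there are $2^{\aleph_0}$ pairwise non-isomorphic 2-generated $Q$-simple groups without simple subnormal subgroups.}

\begin{remark}
Our construction resembles an argument in the paper of Bier and Bogopolski on exponential equations~\cite[Section 8.2]{BB}. They write an equation along the boundary of a disc. A solution cuts the disc by disjoint chords into regions, and the equation splits into equations over peripheral subgroups, which are read around these regions.

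We work in the opposite direction. To impose a relation on an amalgam $A_0\ast_C A_1$, we first choose the chords and add them to $C$ as free generators. Then each region becomes a relation in $A_0$ or $A_1$, and the quotient is again an amalgam. As in~\cite[Section 6]{BB}, the parallel parts of the boundary need special attention: regions with two sides create intersections of conjugates of $C$. We keep one double coset away from these regions, and this preserves acylindrical hyperbolicity. It is possible for all $Q$-translates of a relation at once, because this double coset occurs in only finitely many translates of any given element.

Our chords are tracks in the sense of Dunwoody. Limits of amalgams with growing edge groups were used by Dunwoody~\cite{Dun} and Minasyan~\cite{Min}. The proof of Lemma~\ref{aux} uses a variant of Stallings graphs~\cite{St}.
\end{remark}

The construction uses infinitely many relations and leaves the following question open.

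\medskip

\noindent
{\bf Problem.} Can a finitely presented acylindrically hyperbolic group be characteristically simple?

\section{Definitions and preliminary statements}

\subsection{General notation}
We write $[a,b]=a^{-1}b^{-1}ab$. The free group with basis $E$ is denoted by $F(E)$, and the normal closure of $\RR$ by $\ncl{\RR}$. The index $\e$ always takes the values $0,1$.

Let $H=A_0\ast_CA_1$. Elements of $A_\e\setminus C$ are said to have {\it type} $\e$. A product $v_1\dots v_n$ is {\it alternating} if each $v_j$ has a type and neighbouring factors have different types.

\subsection{Acylindrically hyperbolic groups}
A group is {\it acylindrically hyperbolic} if it has a non-elementary acylindrical action on a hyperbolic space~\cite{Osin}. We use this notion only through the following two theorems.

\begin{theorem}\label{MO} {\rm (see~\cite[Corollary 2.2]{MO})}
Let $H=A_0\ast_CA_1$, where $A_0\neq C\neq A_1$. If $C\cap x^{-1}Cx$ is finite for some $x\in H$, then $H$ is virtually cyclic or acylindrically hyperbolic.
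\end{theorem}

\begin{theorem}\label{AH} {\rm (\cite{DGO,Osin}, see also~\cite[Section 3.2]{MO})}
Let $H$ be acylindrically hyperbolic. Then $H$ is SQ-universal, and in particular not simple. Its amenable radical is finite, and its infinite normal subgroups are acylindrically hyperbolic. If $H=H_1\times H_2$, then $H_1$ or $H_2$ is finite.
\end{theorem}

\subsection{Quasimorphisms}
A map $\psi:H\rightarrow\mathbb{R}$ is a {\it quasimorphism} if its {\it defect} $\Delta=\sup_{g,h}|\psi(gh)-\psi(g)-\psi(h)|$ is finite. It is {\it homogeneous} if $\psi(g^n)=n\psi(g)$ for all $g\in H$ and $n\in\mathbb{Z}$. Every quasimorphism is at bounded distance from the homogeneous quasimorphism $g\mapsto\lim\psi(g^n)/n$. A homogeneous quasimorphism is constant on conjugacy classes and satisfies $|\psi([a,b])|\leqslant\Delta$, see~\cite[Section 2.2]{Cal}.

\subsection{Families}
Until the end of Section~7, we fix a countably infinite group~$Q$. The following language expresses that something happens uniformly in $\gamma\in Q$.

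A {\it family} in a group $G$ is a map $U$ assigning a subset $U(\gamma)\subseteq G$ to each $\gamma\in Q$. Subsets of $G$ are regarded as constant families. Inclusions, unions, intersections, products and inverses of families are defined pointwise. The {\it shift} of $U$ by $\delta\in Q$ is the family $\gamma\mapsto U(\gamma\delta)$.

For a collection $\mathcal{S}$ of families, let $[\mathcal{S}]$ be the smallest collection which contains $\mathcal{S}$ and $\{1\}$ and is closed under subfamilies, finite unions, products, inverses and shifts. Every member of $[\mathcal{S}]$ is contained in some $V^n$, where $V$ is a finite union of $\{1\}$, shifts of members of $\mathcal{S}$ and their inverses. Therefore, for any homomorphism $\rho$,
$$
U\in[\mathcal{S}]\ \Longrightarrow\ \rho(U)\in[\rho(\mathcal{S})].\eqno{(2.1)}
$$

\section{Chord diagrams}

Let $W=v_1\dots v_n$ be an alternating product of even length. We divide the boundary of a disc by $n$ points into $n$ arcs and label them by $v_1,\dots,v_n$. These arcs, and also their labels, are called {\it corners}.

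A {\it chord diagram} for $W$ is a system of disjoint oriented chords such that each of the $n$ points is an endpoint of exactly one chord. We label the chords by distinct new letters. The chords cut the disc into {\it regions}. Around a region we read a {\it region word}
$$
a_1e_1a_2e_2\dots a_de_d,\eqno{(3.1)}
$$
where the $a_j$ are corners and the $e_j$ are letters or their inverses. For any word of the form (3.1), we call $d$ its {\it degree} and $a_1,\dots,a_d$ its corners.

On each side of a chord there is an even number of points. Hence all corners of a region have the same type, and each chord separates two regions of different types.

\begin{lemma}\label{disc}
Let $G$ be a group containing $v_1,\dots,v_n$. Let $E$ be the set of letters and $\RR$ the set of region words of a chord diagram for $W$. Then the inclusion of $G$ induces an isomorphism $G/\ncl{W}\cong (G\ast F(E))/\ncl{\RR}$.
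\end{lemma}

{\it Proof.} Each letter occurs in exactly two region words, once in each and with opposite exponents. Eliminating this letter by a Tietze transformation amounts to erasing the chord. When all chords are erased, only the relator $W$ remains.\hfill $\Box$

\medskip

The same argument applies to any set of discs with disjoint sets of letters.

Suppose that each corner is declared to be {\it rigid} or {\it free}. A {\it block} is a maximal sequence of cyclically consecutive rigid corners.

\begin{lemma}\label{chords}
Suppose that each block has at most $\ell$ corners and that at most $\sigma$ blocks are distinguished. Suppose also that there are $M=6(\sigma+1)(\ell+1)$ cyclically consecutive free corners. Then there exists a chord diagram for $W$ such that
\begin{enumerate}
\item[{\rm (1)}] no rigid corner lies in a region of degree $1$,
\item[{\rm (2)}] every corner of a distinguished block lies in a region of degree $3$.
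\end{enumerate}
\end{lemma}

{\it Proof.} Let $\eta_1,\dots,\eta_{M-1}$ be the points between the given $M$ free corners, listed in the positive direction. The other points form a linearly ordered sequence. The free corners divide it into {\it clusters} of at most $\ell+1$ points. Each cluster is either a single point or the set of endpoints of the corners of a block.

The clusters of distinguished blocks divide the remaining clusters into at most $\sigma+1$ intervals. In each interval we process the clusters from left to right. We join the first unused point of the current cluster to the last unused point of the preceding clusters of this interval, and repeat this as long as both points exist. After a cluster has been processed, the unused points of the processed part lie in a single cluster, and none of them lies between the ends of a chord.

At the end, there remain $t\leqslant(2\sigma+1)(\ell+1)$ unused points besides the $\eta_j$. We denote them by $\xi_1,\dots,\xi_t$, going from $\eta_1$ in the negative direction. Note that $3t\leqslant M-1$. For $j=1,\dots,t$, we join $\xi_j$ to $\eta_{3j-2}$, and $\eta_{3j-1}$ to $\eta_{3j}$. The remaining points $\eta_j$ are consecutive and their number is even, so we join them in adjacent pairs.

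All these chords are disjoint. No chord has both ends in one cluster, which gives~(1). A corner of a distinguished block has the endpoints $\xi_{j+1},\xi_j$ for some~$j$. The other corners of its region are $[\eta_{3j-2},\eta_{3j-1}]$ and $[\eta_{3j},\eta_{3j+1}]$. This gives~(2).\hfill $\Box$

\section{An auxiliary lemma}

In this section we study the effect of region words on one factor of an amalgam.

Let $A$ be a group, $D$ a subgroup of $A$, and $E$ a set of letters. Let $\RR$ be a set of words of the form (3.1) with $d\geqslant 2$, $a_j\in A\setminus D$ and $e_j\in E^{\pm1}$. We assume that each letter has at most one occurrence in the whole of $\RR$. We set
$$
A'=(A\ast F(E))/\ncl{\RR},\qquad D'=\langle D,E\rangle\leqslant A'.
$$
Eliminating the last letter of each word of $\RR$, we obtain $A'=A\ast F(E^{\circ})$, where $E^{\circ}$ consists of the remaining letters. Thus every $w\in A'$ has a unique {\it reduced form}
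$$
w=s_0f_1s_1\dots f_ks_k,\eqno{(4.1)}
$$
where $s_j\in A$, $f_j\in (E^{\circ})^{\pm1}$, and $s_j\neq1$ whenever $f_{j+1}=f_j^{-1}$. The $s_j$ are called {\it syllables}.

Let $\RR_w$ be the set of words of $\RR$ which have a letter in common with (4.1). Let $E_w$ be the set of letters occurring in (4.1) or in $\RR_w$. Let $S_w$ consist of $1$, the syllables of $w$, the corners of the words of $\RR_w$, and the inverses of these elements.

\begin{lemma}\label{aux} The following statements hold.
\begin{enumerate}
\item[{\rm (1)}] $D'=D\ast F(E)$ and $A\cap D'=D$.
\item[{\rm (2)}] If the element {\rm (4.1)} lies in $D'$, then it is a product of at most $2k+1$ elements of $(S_w^3\cap D)\cup E_w^{\pm1}$.
\item[{\rm (3)}] Let $x\in A\setminus D$. Suppose that no word of degree $2$ in $\RR$ has a corner in $Dx^{\pm1}D$. Then
$$D'\cap x^{-1}D'x=D\cap x^{-1}Dx.$$
Moreover, if $w\in D'x^{\pm 1}D'$, then $S_w^3$ meets $Dx^{\pm1}D$.
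\end{enumerate}
\end{lemma}

{\it Proof.} After inverting some letters, we may assume that all $e_j$ lie in $E$.

We define a right $A$-set $Y$. It consists of the {\it main orbit} $D\backslash A$, with the base point $o=D$, and of one free orbit for each word (3.1) of $\RR$ and each $j$ with $2\leqslant j\leqslant d-1$. For a fixed word, we choose a point $y_j$ in each of these free orbits, and we set $y_1=o$ and $y_d=oa_d^{-1}$.

For every $e\in E^{\circ}$ we draw a {\it base loop} at $o$ with the label $e$. For every word of $\RR$ we draw the arrows
$$
y_ja_j\overset{e_j}{\longrightarrow}y_{j+1},\qquad j=1,\dots,d-1,
$$
and call them the {\it chain} of this word. Since $a_1,a_d\notin D$, no arrow of a chain is incident to $o$. Thus each letter of $E^{\circ}$ defines a partial injection of $Y$, whose domain consists of $o$ and at most one other point.

Words of the form (4.1) can now be read in $Y$ whenever the required arrows exist. If a word can be read from a point, then so can its reduced form, with the same endpoint. Hence the elements of $A'$ whose reduced forms can be read from $o$ to $o$ form a subgroup. It contains $D$, $E^{\circ}$ and all elements $e_d^{-1}=a_1e_1\dots e_{d-1}a_d$. Therefore it contains~$D'$.

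\medskip

Let $w\in D'$ and read its reduced form from $o$. Having entered a free orbit, we cannot leave it along the same arrow, since this would require a subword $f\cdot1\cdot f^{-1}$. Therefore the path consists of base loops and {\it complete} chains, traversed in either direction and separated by syllables acting on the main orbit. A chain goes from $oa_1$ to $oa_d^{-1}$ and spells $a_1^{-1}e_d^{-1}a_d^{-1}$. It follows that
$$
w=b_0g_1b_1\dots g_nb_n,\qquad n\leqslant k,\quad g_i\in E_w^{\pm1},\eqno{(4.2)}
$$
where each $b_i$ lies in $S_w^3$ and fixes $o$. This proves (2). The case $k=0$ gives $A\cap D'=D$.

Now take any reduced word $b_0g_1b_1\dots g_nb_n$ of $D\ast F(E)$ with $n\geqslant1$, and substitute the expressions for the eliminated letters. The resulting word can be read from~$o$. A cancellation in it would mean that an arrow is traversed and immediately traversed back. This forces $g_{i+1}=g_i^{-1}$ for some $i$. But then the syllable between the two letters is conjugate to $b_i\neq1$. Hence the word is reduced, and (1) follows.

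\medskip

It remains to prove (3).

\medskip

{\bf Claim.} Suppose that a reduced word (4.1) with $k\geqslant1$ can be read both from $o$ and from $ox$. Then $k=1$. Moreover, one of the two readings ends in a free orbit, which belongs to a word of degree at least $3$ with a corner in $Dx^{\pm1}D$.

\medskip

{\it Proof.} The points $os_0$ and $oxs_0$ are distinct points of the main orbit, and both lie in the domain of $f_1$. Hence $\{os_0,oxs_0\}=\{o,oa\}$, where, for some word of $\RR$, either $f_1=e_1$ and $a=a_1$, or $f_1=e_{d-1}^{-1}$ and $a=a_d^{-1}$. It follows that $a\in Dx^{\pm1}D$, and so $d\geqslant3$. After the letter $f_1$, one reading is at $o$ and the other is in a free orbit.

Suppose that $k\geqslant2$ and $f_1=e_1$; the other case is symmetric. The reading in the free orbit forces $s_1=a_2$ and $f_2=e_2$. Then the other reading arrives at the point $oa_2\neq o$ of the main orbit. This point is not in the domain $\{o,y_2a_2\}$ of $e_2$, a contradiction.\hfill $\Box$

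\medskip

An element of $D'\cap x^{-1}D'x$ can be read from $o$ to $o$ and from $ox$ to $ox$. By the claim it lies in $A$, and hence in $D\cap x^{-1}Dx$.

Finally, since $S_w=S_{w^{-1}}$, it suffices to consider $w=w_1xw_2$ with $w_1,w_2\in D'$. Suppose that exactly $n$ pairs of letters cancel when the reduced forms of $w_1x$ and $w_2$ are multiplied. The cancelled initial part of $w_2$ can be read from $o$. It is also an initial part of $x^{-1}w_1^{-1}$, so it can be read from $ox$. By the claim, $n\leqslant1$.

\medskip

{\it Case 1.} Suppose that $n=0$. Then $w$ has the syllable $s=s'xs''$, where $s'$ is the last syllable of $w_1$ and $s''$ is the first syllable of $w_2$. All letters of $w_1$ and $w_2$ occur in $w$. By the description of paths preceding (4.2), there exist $\alpha,\beta\in S_w$ with $\alpha s'\in D$ and $s''\beta\in D$. Then $\alpha s\beta\in S_w^3\cap DxD$.

\medskip

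{\it Case 2.} Suppose that $n=1$. By the claim, the path of $w_1^{-1}$ or of $w_2$ begins with the complete chain of a word $R$ of degree at least $3$ which has a corner in $Dx^{\pm1}D$. This chain has at least two letters, and only one of them cancels. Hence $R\in\RR_w$, and this corner lies in $S_w$.\hfill $\Box$

\section{Marked amalgams}

The following definition lists the properties which are preserved during the construction.

\begin{definition}
A {\it marked amalgam} is a countable group $H=A_0\ast_CA_1$ together with
\begin{itemize}
\item an element $x\in A_0$,
\item disjoint infinite sets $I_0,I_1$ and elements $p_{i,\gamma}\in A_\e$ for $i\in I_\e$, $\gamma\in Q$,
\item collections $\LL_\e=[\LL_\e]$ of families in $A_\e$, called {\it local} families,
\end{itemize}
which satisfy conditions (M1)--(M4) below. We put $I=I_0\cup I_1$ and denote by $p_i$ the family $\gamma\mapsto\{p_{i,\gamma}\}$. For $J\subseteq I$ we set
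$$
D_\e(J)=\langle C,\ p_{i,\gamma}\ (i\in J\cap I_\e,\ \gamma\in Q)\rangle,\qquad D_\e=D_\e(I).
$$
The elements of $D_0x^{\pm1}D_0$ are called {\it special}.
\begin{enumerate}
\item[(M1)] $D_\e$ is the free product of $C$ and the infinite cyclic groups $\langle p_{i,\gamma}\rangle$, where $(i,\gamma)\in I_\e\times Q$.
\item[(M2)] $D_0\cap x^{-1}D_0x=1$.
\item[(M3)] $p_i\in\LL_\e$ for $i\in I_\e$. Every $U\in\LL_\e$ with $U\subseteq D_\e$ belongs to
$$\bigl[(\LL_0\cap\LL_1)\cup\{p_i\,|\,i\in I_\e\}\bigr].$$
\item[(M4)] If $U\in\LL_0$, then $U(\gamma)$ contains a special element for only finitely many~$\gamma$.
\end{enumerate}
An action of $Q$ on $H$ by automorphisms is {\it compatible} if $\gamma(p_{i,1})=p_{i,\gamma}$ for all $i$ and $\gamma$, and if for every $h\in H$ the {\it orbit family} $\gamma\mapsto\{\gamma(h)\}$ belongs to $[\LL_0\cup\LL_1]$.
\end{definition}

A compatible action is not required to preserve $A_0$, $A_1$ or $C$. The last condition can be checked on generators, since the elements satisfying it form a $Q$-invariant subgroup.

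By (M2) we have $x\notin D_0$, so no element of $D_0$ is special. The members of $\LL_0\cap\LL_1$ take values in $C$. Hence, by (M3), for every $U\in\LL_\e$ there is a finite set $J\subseteq I$ with $U\cap D_\e\subseteq D_\e(J)$. We call such $J$ a {\it support} of $U$; it is also a support of all shifts of $U$. Applying (2.1) to the retraction $D_\e\rightarrow C$, we obtain
$$
U\cap C\in\LL_0\cap\LL_1\quad\text{for every }U\in\LL_\e.\eqno{(5.1)}
$$

\subsection{Regular elements}
Suppose that a compatible action is given. An element $z\in H$ is called {\it $\e$-regular} if there exist $\ell\in\mathbb{N}$, $U_0\in\LL_0$ and $U_1\in\LL_1$ with the following property. For every $\gamma\in Q$, the element $\gamma(z)$ is an alternating product of at most $\ell$ factors from $U_0(\gamma)\cup U_1(\gamma)$, whose first and last factors have type $\e$. We always fix one such product for each $\gamma$.

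\begin{lemma}\label{regular}
Every nontrivial $h\in H$ has an $\e$-regular conjugate.
\end{lemma}

{\it Proof.} By compatibility, there exist $\ell$ and local families $U_0,U_1$ containing $\{1\}$ such that each $\gamma(h)$ is a product of at most $\ell$ elements of $U_0(\gamma)\cup U_1(\gamma)$. Whenever two neighbouring factors lie in the same subgroup $A_0$ or $A_1$, we multiply them. By (5.1), the new factors again lie in local families. After at most $\ell$ such steps, each product is alternating or consists of one element of $C$.

Adding trivial factors at the ends if necessary and enlarging $U_0,U_1$, we obtain $\gamma(h)=v_1\dots v_n$, where $n\leqslant\ell+2$ is odd, the factors lie in turn in $U_\e(\gamma)$ and $U_{1-\e}(\gamma)$, and $v_2,\dots,v_{n-1}\notin C$.

Let $J$ be a support of $U_\e$. We choose $i\in I_\e\setminus J$ and write $p=p_{i,\gamma}$. By (M1), the subgroup $D_\e(J)$ does not meet the subsets $p^{-1}C$, $Cp$ and $p^{-1}(C\setminus\{1\})p$ of~$D_\e$. Hence $pv_1\notin C$ and $v_np^{-1}\notin C$. If $n=1$, then $v_1\neq1$, and so $pv_1p^{-1}\notin C$. Therefore $p_{i,1}hp_{i,1}^{-1}$ is $\e$-regular.\hfill $\Box$

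\subsection{Extensions}
A marked amalgam $H'=A_0'\ast_{C'}A_1'$ is called an {\it extension} of $H$ if the following conditions hold:
\begin{itemize}
\item $A_0',A_1',C'$ are free products of $A_0,A_1,C$, respectively, with free groups, and the embeddings $C'\rightarrow A'_\e$ extend the embeddings $C\rightarrow A_\e$;
\item $I'_\e\subseteq I_\e$, and the elements $x$ and $p_{i,\gamma}$, $i\in I'$, are unchanged;
\item $\LL_\e\subseteq\LL'_\e$ and $A_\e\cap D'_\e\subseteq D_\e$.
\end{itemize}
This relation is transitive. The induced homomorphism $H\rightarrow H'$ need not be injective.

\begin{lemma}\label{spare}
Let $T_0,T_1$ be disjoint finite sets of new letters. Replacing $A_\e$ by $A_\e\ast F(T_\e)$ and $\LL_\e$ by $\LL'_\e=[\LL_\e\cup\{T_\e\}]$, we obtain an extension of $H$.
\end{lemma}

{\it Proof.} The subgroups $D_\e$ do not change. If $U\in\LL'_\e$, then $U\cap A_\e\in\LL_\e$ by (2.1), applied to the retraction onto $A_\e$. This gives (M3) and (M4).\hfill $\Box$

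\begin{definition}\label{system}
An {\it admissible system} over $H$ consists of pairwise disjoint sets $E(\gamma)$, $\gamma\in Q$, of new letters and of sets $\RR_\e(\gamma)$ of words (3.1) with $a_j\in A_\e\setminus C$ and $e_j\in E(\gamma)^{\pm1}$, subject to the following conditions.
\begin{enumerate}
\item[(E1)] There is $L\geqslant1$ with $|E(\gamma)|\leqslant L$ for all $\gamma$. Each letter of $E(\gamma)$ has at most one occurrence in $\RR_0(\gamma)$ and at most one in $\RR_1(\gamma)$. The sets of corners of $\RR_\e(\gamma)$ form a family from $\LL_\e$.
\item[(E2)] No word of degree $2$ has a special corner.
\item[(E3)] There is a finite set $J_\ast\subseteq I$ with the following properties. The corner of any word of degree $1$ in $\RR_\e(\gamma)$ is $p_{j,\gamma}$ for some $j\in J_\ast$, and this element occurs as a corner only once in the whole system. Any corner lying in $D_\e$ either equals some $p_{j,\delta}$ with $j\in J_\ast$ or lies in $D_\e(I\setminus J_\ast)$.
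\end{enumerate}
\end{definition}

We denote by $\mathcal{E}$ and $\RR_\e$ the unions of the sets $E(\gamma)$ and $\RR_\e(\gamma)$ over all $\gamma$.

\begin{proposition}\label{ext}
For any admissible system, the group
$$
H'=(H\ast F(\mathcal{E}))/\ncl{\RR_0\cup\RR_1}
$$
has the structure of an extension of $H$ in which the family $E$ belongs to $\LL'_0\cap\LL'_1$.
\end{proposition}

{\it Proof.} Let $J\supseteq J_\ast$ be a common support of the two families of corners. We set
$$
I'_\e=I_\e\setminus J,\qquad A'_\e=(A_\e\ast F(\mathcal{E}))/\ncl{\RR_\e},
$$
$$
C'=C\ast F(\mathcal{E}),\qquad \LL'_\e=[\LL_\e\cup\{E\}].
$$
The corners of words of degree $1$ will be called {\it leaves}. Let $\widetilde D_\e$ be the subgroup generated by $D_\e(I')$ and the leaves of type $\e$. It is a free factor of $D_\e$.

No corner $a$ of a word of degree at least $2$ lies in $\widetilde D_\e$. Indeed, suppose that $a\in D_\e$. By (E3), either $a=p_{j,\delta}$ with $j\in J_\ast$ and $a$ is not a leaf, or $a\in D_\e(J\setminus J_\ast)\setminus C$. In both cases $a\notin\widetilde D_\e$ by (M1).

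Each word of degree $1$ in $\RR_\e$ identifies its letter with a leaf or its inverse. We eliminate these letters. Then Lemma~\ref{aux} applies to $A_\e$, $\widetilde D_\e$, the remaining letters and the remaining words of $\RR_\e$. By part (1), the subgroup generated by $\widetilde D_\e$ and $\mathcal{E}$ in $A'_\e$ is
$$
D'_\e=C\ast F(\mathcal{E})\ast F(p_{i,\gamma}\,|\,i\in I'_\e,\ \gamma\in Q),
$$
and $A_\e\cap D'_\e=\widetilde D_\e\subseteq D_\e$. Thus $C'$ embeds into $A'_0$ and $A'_1$, and (M1) holds. Comparing presentations, we see that $H'=A'_0\ast_{C'}A'_1$. Each $A'_\e$ is a free product of $A_\e$ and a free group. By (E2), part (3) of Lemma~\ref{aux} applies for $\e=0$, and it gives (M2).

\medskip

Now let $U\in\LL'_\e$. There exist $V\in\LL_\e$, a finite set $\Phi\subseteq Q$ and $n\geqslant1$ such that
$$
U\subseteq(V\cup E_\Phi^{\pm1})^n,\qquad\text{where }\ E_\Phi(\gamma)=\bigcup_{\delta\in\Phi}E(\gamma\delta).
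$$
We may assume that $V=V^{-1}$ and that $V(\gamma)$ contains $1$ and all corners of $\RR_\e(\gamma\delta)$ for $\delta\in\Phi$. We set $W=V^{3nL}\in\LL_\e$.

Let $w\in U(\gamma)$. Since all words have degree at most $L$, the reduced form of $w$ has at most $nL$ letters, and its syllables lie in $V(\gamma)^{nL}$. All its letters belong to $E_\Phi(\gamma)$. Hence
$$
S_w^3\subseteq W(\gamma),\qquad E_w\subseteq E_\Phi(\gamma).\eqno{(5.2)}
$$
If $\e=0$ and $w\in D'_0x^{\pm1}D'_0$, then $W(\gamma)$ meets $D_0x^{\pm1}D_0$ by (5.2) and Lemma~\ref{aux}(3). This happens for only finitely many $\gamma$, which proves (M4).

Suppose that $U\subseteq D'_\e$. By (5.2) and Lemma~\ref{aux}(2),
$$
U\subseteq\bigl((W\cap\widetilde D_\e)\cup E_\Phi^{\pm1}\bigr)^{2nL+1}.\eqno{(5.3)}
$$
We use (M3) for $H$ and apply (2.1) to the retraction $D_\e\rightarrow\widetilde D_\e$ which kills the remaining $p_{i,\gamma}$. This gives
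$$
W\cap\widetilde D_\e\in\bigl[(\LL_0\cap\LL_1)\cup\{p_i\cap\widetilde D_\e\,|\,i\in I_\e\}\bigr].
$$
For $i\in I'_\e$ we have $p_i\cap\widetilde D_\e=p_i$. For the other $i$ we have $p_i\cap\widetilde D_\e\subseteq E^{\pm1}$, since a leaf $p_{i,\gamma}$ comes from a word of $\RR_\e(\gamma)$. As $E\in\LL'_0\cap\LL'_1$, condition (M3) for $H'$ follows from~(5.3).\hfill $\Box$

\section{Two kinds of relations}

In this section $H$ is a marked amalgam with a compatible action. By a {\it $Q$-extension} we mean an extension $H'$ with a compatible action such that the homomorphism $H\rightarrow H'$ is $Q$-equivariant.

The first lemma will give finite generation and the statement on quasimorphisms.

\begin{lemma}\label{first}
For every nontrivial $h\in H$ there exist a conjugate $z$ of $h$ and $M\geqslant1$ with the following property. For any $m\geqslant1$, there is a $Q$-extension of $H$ in which a relation
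$$
\gamma_1(z)b_1\,\gamma_2(z)b_2\dots\gamma_m(z)b_m\cdot q_1q_2\dots q_M=1\eqno{(6.1)}
$$
holds, where $\gamma_1,\dots,\gamma_m\in Q$ and all $b_i,q_j$ belong to $\{p_{i,1}\,|\,i\in I\}$.
\end{lemma}

{\it Proof.} Let $z$ be a $0$-regular conjugate of $h$, with the data $\ell,U_0,U_1$. By (M4), the set $B$ of those $\gamma$ for which $\gamma(z)$ has a special factor is finite. We set $M=6(|B|+1)(\ell+1)$.

Since $Q$ is infinite, we can choose distinct $\gamma_1,\dots,\gamma_m\in Q$. We choose $b_1,\dots,b_m$ of type $1$ and $q_1,\dots,q_M$ of types $0,1,\dots,0,1$. We take them of the form $p_{j,1}$, with pairwise distinct indices $j$ outside a common support of $U_0$ and $U_1$. Let $J_\ast$ be the set of these indices, and let $r$ be the left side of (6.1).

For $\gamma\in Q$, we substitute into $\gamma(r)$ the fixed products for the elements $\gamma\gamma_i(z)$. We obtain an alternating product of even length at most $m(\ell+1)+M$. We declare the corners $\gamma(b_i)$ and $\gamma(q_j)$ free and all others rigid. The blocks are the products for $\gamma\gamma_i(z)$. We distinguish those with $\gamma\gamma_i\in B$; there are at most $|B|$ of them.

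Choose a chord diagram by Lemma~\ref{chords}. Let $E(\gamma)$ be its set of letters and $\RR_\e(\gamma)$ its set of region words of type $\e$. Condition (E1) is clear. Special corners occur only in distinguished blocks, so (E2) follows from Lemma~\ref{chords}(2). Condition (E3) follows from Lemma~\ref{chords}(1) and the choice of $J_\ast$.

By Lemma~\ref{disc}, the extension given by Proposition~\ref{ext} is the group
$$H'=H/\ncl{\gamma(r)\,|\,\gamma\in Q}.$$
The action of $Q$ descends to a compatible action on $H'$.\hfill $\Box$

\medskip

The second lemma will give $Q$-simplicity. Here the free corners must lie in the normal closure of a given orbit, so the elements $p_{i,\gamma}$ cannot play this role. We use commutators with new generators instead.

\begin{lemma}\label{second}
For any $g,h\in H$ with $h\neq1$, there exists a $Q$-extension of $H$ in which $g$ lies in the normal closure of $\{\gamma(h)\,|\,\gamma\in Q\}$.
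\end{lemma}

{\it Proof.} We may assume that $g\neq1$. Let $z$ be a $0$-regular conjugate of $g$. For each $\e$ we choose a $(1-\e)$-regular conjugate $z_\e$ of $h$ and an element $q_\e=p_{j,1}$ with $j\in I_\e$. The element
$$
w_\e=q_\e z_\e q_\e z_\e q_\e^{-2}
$$
is a product of two conjugates of $h$. For every $\gamma$ we obtain an alternating product
$$
\gamma(w_\e)=v_1v_2\dots v_n,\qquad v_1=\gamma(q_\e),\quad v_n=v_1^{-2},\eqno{(6.2)}
$$
where $n\geqslant5$ is odd and the factors lie in local families.

Let $\ell$ bound the lengths of these products and of the products for all $\gamma(z)$. By (M4), the set $B$ of those $\gamma$ for which $\gamma(w_0)$ or $\gamma(w_1)$ has a special factor is finite. We set
$$
k=\ell(2|B|+1),\qquad M=6(k+1)^2.
$$
We choose an odd number $m\geqslant k(M+1)$ and distinct $\gamma_1,\dots,\gamma_m\in Q$. Let $\e(i)\in\{0,1\}$ be the parity of $i$.

We take new letters $t_{i,\gamma}$, where $1\leqslant i\leqslant m$ and $\gamma\in Q$. Let $H^+$ be the free product of $H$ and the free group on these letters. We extend the action to $H^+$ by $\delta(t_{i,\gamma})=t_{i,\delta\gamma}$ and define
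$$
y_i=[t_{i,1},\gamma_i(w_{\e(i)})],\qquad r=zy_1\dots y_m,\qquad H'=H^+/\ncl{\gamma(r)\,|\,\gamma\in Q}.
$$
Then $Q$ acts on $H'$, and $g$ lies in the normal closure of the orbit of $h$ in $H'$. It remains to show that $H'$ is a $Q$-extension of $H$.

We call a pair $(i,\gamma)$ {\it bad} if $\gamma\gamma_i\in B$, and {\it good} otherwise. There are finitely many bad pairs, and at most $|B|$ of them for each $\gamma$. For a given pair, we write $t=t_{i,\gamma}$ and denote by $v_1\dots v_n$ the product (6.2) for $\gamma\gamma_i(w_{\e(i)})$.

\medskip

{\it Case 1.} Suppose that $(i,\gamma)$ is bad. We add $t$ to $A_{\e(i)}$ as a free generator. Then
$$
\gamma(y_i)=(t^{-1}v_n^{-1})\,v_{n-1}^{-1}\dots v_2^{-1}\,(v_1^{-1}tv_1)\,v_2\dots v_n\eqno{(6.3)}
$$
is an alternating product of $2n-1$ factors, which begins and ends with type $\e(i)$. By Lemma~\ref{spare}, doing this for all bad pairs gives an extension $\overline H$ of $H$.

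\medskip

{\it Case 2.} Suppose that $(i,\gamma)$ is good. By Tietze transformations, we replace the generator $t$ by the letters
$$c_j=(v_1\dots v_j)^{-1}\,t\,(v_1\dots v_j),\qquad 1\leqslant j\leqslant n-1,$$
and the relators
$$
v_j^{-1}c_{j-1}v_jc_j^{-1},\qquad 2\leqslant j\leqslant n-1.\eqno{(6.4)}
$$
These are words of degree $2$ without special corners. Since $v_n=v_1^{-2}$, we have
$$
\gamma(y_i)=(v_1c_1^{-1}v_1^{-1})(v_n^{-1}c_{n-1}v_n)=v_1\,c_1^{-1}\,v_1\,c_{n-1}\,v_1^{-2}.\eqno{(6.5)}
$$

\medskip

Now we fix $\gamma$ and write $\gamma(r)$ along the boundary of a disc. The factors of $\gamma(z)$ and of the products (6.3) are rigid corners. For each good pair, we treat $\gamma(y_i)$ formally as a single free corner of type $\e(i)$. Since $m$ is odd, the types alternate cyclically.

There are at least one and at most $k$ rigid corners, and at least $kM$ free corners. Hence there are $M$ cyclically consecutive free corners. We distinguish all blocks and apply Lemma~\ref{chords} with both parameters equal to $k$. In the resulting chord diagram, every rigid corner lies in a region of degree $3$.

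In the region words we replace each free corner by the right side of (6.5). This raises the degree by $2$ for each free corner. Consequently, {\it all} region words now have degree at least $3$.

Let $E(\gamma)$ consist of the letters of the chords and the letters $c_j$ of all good pairs $(i,\gamma)$. Let $\RR_\e(\gamma)$ consist of the new region words of type $\e$ and those words (6.4) of these pairs whose corners have type $\e$.

We check that this is an admissible system over $\overline H$. For $2\leqslant j\leqslant n-2$, the letter $c_j$ occurs in two words (6.4), and their types differ. Each of $c_1$ and $c_{n-1}$ occurs in one word (6.4), of type $1-\e(i)$, and in one region word, of type $\e(i)$. The sets $E(\gamma)$ have bounded size. The corners lie outside $C$ and form local families. Thus (E1) holds. The only words of degree $2$ are the words (6.4), so (E2) holds. There are no words of degree $1$, so (E3) holds with $J_\ast=\emptyset$.

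By Lemma~\ref{disc}, the extension of $\overline H$ given by Proposition~\ref{ext} is the group $H'$. It remains to check that the orbit family of $t_{i,1}$ lies in $[\LL'_0\cup\LL'_1]$. For bad pairs, $t_{i,\gamma}$ belongs to one of the finite sets from Lemma~\ref{spare}. For good pairs, $t_{i,\gamma}=v_1c_1v_1^{-1}$, where $v_1=\gamma\gamma_i(q_{\e(i)})$ and $c_1\in E(\gamma)$. Hence the action is compatible.\hfill $\Box$

\section{Theorem A and its proof}

\noindent
{\bf Theorem A.} {\it Let $Q$ be a countably infinite group and $K$ a countable group. Then $K$ embeds into a 2-generated acylindrically hyperbolic group $H$ on which $Q$ acts by automorphisms so that the following hold.
\begin{enumerate}
\item[{\rm (1)}] $H$ is $Q$-simple. In particular, it is characteristically simple.
\item[{\rm (2)}] Every $Q$-invariant quasimorphism on $H$ is bounded.
\item[{\rm (3)}] $H$ is directly indecomposable and has no simple subnormal subgroups.
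\item[{\rm (4)}] $H=A_0\ast_CA_1$, where $A_1$ and $C$ are free and $A_0$ is a free product of a free group and copies of $K$. In particular, $H$ is torsion-free if $K$ is.
\end{enumerate}}

\medskip

{\it Proof.} We first construct a marked amalgam to start with. In the free group $F=F(u_0,u_1)$ we consider the subgroups
$$
B_\e=\langle u_\e,u_{1-\e}^3\rangle,\qquad B=\langle u_0^3,u_1^3\rangle.
$$
Then $F=B_0\ast_BB_1$. Let $N_\e$ be the kernel of the homomorphism $B_\e\rightarrow\mathbb{Z}/3$ which sends $u_\e$ to $1$ and $u_{1-\e}^3$ to $0$. By Schreier's method,
$$N_\e=B\ast F(d_{\e,1},d_{\e,2}),\qquad\text{where }\ d_{\e,j}=u_\e^ju_{1-\e}^3u_\e^{-j}.$$
The commutators $[d_{\e,1}^n,d_{\e,2}]$, $n\geqslant1$, freely generate a free group. We denote them by $\pi_i$, $i\in I_\e$.

Let $H^{(0)}$ be the free product of copies of $F\ast\langle x\rangle\ast K$ indexed by $Q$, where $\langle x\rangle$ is infinite cyclic. The group $Q$ permutes these copies by left multiplication. We identify $F\ast\langle x\rangle\ast K$ with the copy of index $1$. Let $A_0^{(0)}$, $A_1^{(0)}$ and $C^{(0)}$ be generated by all copies of $B_0\ast\langle x\rangle\ast K$, of $B_1$ and of $B$, respectively. We put $p_{i,\gamma}=\gamma(\pi_i)$. Let $\LL^{(0)}_\e$ consist of all subfamilies of the families $\gamma\mapsto\gamma(\Pi)$, where $\Pi\subseteq A^{(0)}_\e$ is finite.

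\medskip

{\bf Claim.} $H^{(0)}$ is a marked amalgam with a compatible action, and $u_1\notin D_1^{(0)}$.

\medskip

{\it Proof.} The decomposition of $H^{(0)}$ as an amalgam, condition (M1) and compatibility follow from the construction. We have $u_1\notin D_1^{(0)}$ since $u_1\notin N_1$. The subgroup $D_0^{(0)}$ lies in a free factor of $A_0^{(0)}$ which does not contain $x$. Free factors are malnormal, so (M2) holds.

The subgroups $C^{(0)}$ and $D^{(0)}_\e$ are $Q$-invariant. Hence a local family with values in $D^{(0)}_\e$ is contained in $\gamma\mapsto\gamma(\Pi)$ for a finite set $\Pi\subseteq D^{(0)}_\e$. Writing the elements of $\Pi$ as words in elements of $C^{(0)}$ and the $p_{i,\delta}$, we obtain (M3).

Finally, the generator $x$ of the copy of index $1$ has exponent sum $\pm1$ in every special element. For finite $\Pi$, this generator occurs in $\gamma(\Pi)$ for only finitely many~$\gamma$. This gives (M4).\hfill $\Box$

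\medskip

Now we construct a sequence of $Q$-extensions $H^{(0)}\rightarrow H^{(1)}\rightarrow\dots$. With every element $h$ of every $H^{(n)}$ we associate four tasks:
\begin{itemize}
\item apply Lemma~\ref{first} to $h$ with $m=1$, and with $m=M$;
\item apply Lemma~\ref{second} to $h$ with $g=u_0$, and with $g=u_1$.
\end{itemize}
A task is performed on the current images of $g$ and $h$, and is skipped if the image of $h$ is trivial. All groups are countable. Using a diagonal enumeration, we can therefore arrange that every task comes up at some step.

Let $H$ be the direct limit, with the induced action of $Q$. Then $H=A_0\ast_CA_1$, where $A_\e$ and $C$ are the ascending unions of the groups $A_\e^{(n)}$ and $C^{(n)}$. At each step these groups are replaced by their free products with free groups. This proves (4) and shows that $K$ embeds into $H$.

By (M2), we have $C^{(n)}\cap x^{-1}C^{(n)}x=1$ and $x\notin C^{(n)}$ for all $n$. By the definition of an extension, $u_1\notin D_1^{(n)}$ for all $n$. Hence $C\cap x^{-1}Cx=1$ and $A_0\neq C\neq A_1$. Since $H$ contains the non-abelian free group $B_0$, it is acylindrically hyperbolic by Theorem~\ref{MO}.

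\medskip

Let $h$ be a nontrivial element of $H$. The tasks associated with a preimage of $h$ were not skipped. Relation (6.1) with $m=1$ shows that $\gamma_1(z)$ lies in the subgroup generated by the $\pi_i$. In this task we take $\gamma_1=1$ and $z=p_{i,1}hp_{i,1}^{-1}$, as the proofs of Lemmas~\ref{first} and~\ref{regular} allow. Since all $p_{i,1}=\pi_i$ lie in $\langle u_0,u_1\rangle$, so does $h$. Thus $H$ is generated by $u_0$ and $u_1$.

By Lemma~\ref{second}, both $u_0$ and $u_1$ lie in the normal closure of the orbit of $h$. This proves~(1).

Let $\psi$ be a $Q$-invariant homogeneous quasimorphism on $H$ with defect $\Delta$. Relation (6.1) with $m=M$ has $3M$ factors. The value of $\psi$ on each of the $M$ factors $\gamma_i(z)$ is $\psi(h)$, and the other $2M$ factors are commutators. Therefore
$$
M|\psi(h)|\leqslant(3M-1)\Delta+2M\Delta.
$$
Thus $|\psi|\leqslant5\Delta$ on $H$, and $\psi=0$ by homogeneity. The homogenization of a $Q$-invariant quasimorphism is $Q$-invariant, so (2) follows.

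It remains to prove (3). The amenable radical of $H$ is characteristic and, by Theorem~\ref{AH}, finite. Hence it is trivial, and $H$ is directly indecomposable by the same theorem. Suppose that $N$ is acylindrically hyperbolic with trivial amenable radical and that $1\neq N'\lhd N$. Then $N'$ is infinite, and hence acylindrically hyperbolic. Its amenable radical is normal in $N$, and hence trivial. By induction, every nontrivial subnormal subgroup of $H$ is acylindrically hyperbolic, and therefore not simple.\hfill $\Box$

\medskip

Theorem A$'$ follows by taking $Q=\mathbb{Z}$ and $K=1$.

\section{Proofs of Theorems B and C}

We use the following standard observation.

\begin{lemma}\label{finite}
Let $H$ be a finitely generated $Q$-simple group. If the image of $Q$ in ${\rm Out}(H)$ is finite, then $H$ is a direct product of finitely many simple groups.
\end{lemma}

{\it Proof.} Since $H$ is finitely generated, it has a maximal proper normal subgroup. The $Q$-orbit of this subgroup is finite and has trivial intersection. Let $N_1,\dots,N_k$ be a minimal subset of the orbit with trivial intersection. For each $i$, the subgroup $\bigcap_{j\neq i}N_j$ has nontrivial normal image in the simple group $H/N_i$, so it maps onto it. Hence the embedding $H\rightarrow\prod_iH/N_i$ is surjective.\hfill $\Box$

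\medskip

{\it Proof of Theorem B.} Let $H$ be given by Theorem~A for $Q=\mathbb{Z}$ and $K=1$. The group $G=H\rtimes\mathbb{Z}$ is 3-generated and torsion-free. Suppose that a nontrivial normal subgroup $N$ of $G$ does not contain $H$. Then $N\cap H=1$ by Theorem~A(1), so $N$ centralizes $H$. Hence a nontrivial element of $\mathbb{Z}$ acts on $H$ as an inner automorphism. By Lemma~\ref{finite}, this contradicts Theorem~A(3).\hfill $\Box$

\medskip

{\it Proof of Theorem C.} The first statement follows from Lemma~\ref{finite}. Let $Q$ be infinite. There are $2^{\aleph_0}$ isomorphism types of finitely generated groups $K$, and each of them embeds into a group $H$ as in Theorem~A. Every such $H$ has only countably many finitely generated subgroups. Hence these groups $H$ form $2^{\aleph_0}$ isomorphism classes.\hfill $\Box$

\def\refname{REFERENCES}
\end{document}
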